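\documentclass[11pt]{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amsfonts,amssymb}
\usepackage[utf8]{inputenc}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dur}{dur}
\DeclareMathOperator{\avg}{avg}

\begin{document}

\thispagestyle{empty}
\centerline{\Large\bf Additive approximation of the Euclidean plane by graphs}

\bigskip\bigskip\noindent
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\footnotesize {\bf Abstract.} We construct an unweighted graph with vertex set
$\ZZ^2$ whose distances differ from the Euclidean ones by at most a constant.
This answers a question of Erd\H os left open by Pach, Pollack, and Spencer in
1990. A combinatorial Crofton formula shows that no such graph is planar: on a
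disc of radius $R$, graphs with an excluded minor make an error
$\Omega(\log R)$. Consequently, a graph can be quasi-isometric to a planar graph
without being additively quasi-isometric to any. The obstruction disappears for
real edge lengths: we weight the square grid so that the error is bounded. This
improves the error $O(d^{8/9})$ at distance $d$ obtained in {\it Z. Cai et al.,
The squishy grid problem, 2025.}}

\section{Avant-propos}

Replacing a continuous metric by the shortest-path metric of a graph is a basic
device of discrete geometry, and it is delicate even for the Euclidean plane. The
square grid stretches some distances by a factor $\sqrt2$. Every periodic graph,
seen from afar, is a normed plane with a polygonal unit ball, so its error also
grows linearly. In 1990, Pach, Pollack, and Spencer \cite{PaPoSp} studied the
following question of Erd\H os: are there a graph $G$ with vertex set $\ZZ^2$ and
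a constant $K$ such that
\begin{equation}\label{eq:main}
\bigl|\,d_G(u,v)-|u-v|\,\bigr|\le K\qquad\text{for all }u,v\in\ZZ^2\,?
\end{equation}
They made the relative error at large distances smaller than any prescribed
positive number, and left (\ref{eq:main}) open. Kleiner asked the same question
for arbitrary graphs of bounded degree; see the survey \cite{Be}.

More is known when the edges may have real lengths. The pinwheel tiling has error
$o(d)$ at distance $d$ \cite{RaSa}. Burago and Ivanov \cite{BuIv} obtained a
bounded error with bounded degrees and with edge lengths between two positive
constants. Their graph is glued from two lattices and is not planar, and their
method depends on the lengths being arbitrary real numbers. The planar version,
in which one must choose weights on the edges of the square grid, is the {\it
squishy grid problem} of Cai, Chen, Du, Filtser, Pettie, and Skora \cite{Cai},
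who reached the error $O(d^{8/9})$.

A related question comes from coarse graph theory \cite{GePa}. Nguyen, Scott, and
Seymour \cite{NgScSe} showed that a quasi-isometry to a graph of bounded
path-width can be made additive by giving integer lengths to the edges of the
target, and they asked how far this extends. It fails for general targets
\cite{DaHaHi}. To our knowledge, it was not known whether every graph
quasi-isometric to a planar graph is additively quasi-isometric to some planar
graph.

In this paper, we settle these three questions. The graph sought by Erd\H os
exists, no planar graph is within a bounded additive error of it, and the squishy
grid problem has a solution with bounded error. Our starting point is the
combinatorial Crofton formula of Alexander \cite{Al}, which Chalopin, Chepoi, and
Naves \cite{ChChNa} extended in order to embed Busemann surfaces into $L_1$. It
reads a nonnegative measure on lines off alternating sums of distances. In an
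unweighted planar graph this measure is integral, so it is a finite set of points
in the space of lines. If the graph is close to the plane, this set must have
small discrepancy, and the argument of Schmidt \cite{Sc} and Hal\'asz \cite{Ha}
limits how small. Our two constructions are two ways around this obstruction. The
first is a weighted planar graph with an explicit, diffuse Crofton measure. The
second abandons planarity and uses a tower of double covers to imitate edge
lengths in $2^{-j}\ZZ$ at the $j$th scale. From \cite{BuIv} we borrow the idea of
averaging support functions, the use of an irrational rotation for this purpose,
and the gluing of layers by expensive edges.

\section{Preliminaries}

\subsection{Additive approximations}
Edges have length $1$ unless weights are specified, $d_G$ is the shortest-path
metric of a graph $G$, and $|\cdot|$ is the Euclidean norm. A map
$\varphi:(X,d)\to(X',d')$ is a {\it quasi-isometry} if there are constants
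$A\ge1$ and $C$ such that
$$d(x,y)/A-C\le d'(\varphi(x),\varphi(y))\le A\,d(x,y)+C$$
for all $x,y$, and every point of $X'$ is within distance $C$ of $\varphi(X)$. It
is {\it additive} if one can take $A=1$.

For $K\ge1$, a {\it $(K,R)$-model} is a connected graph $G$ with a map
$f:V(G)\to\RR^2$ such that $\bigl|d_G(u,v)-|f(u)-f(v)|\bigr|\le K$ for all $u,v$,
and every point of the disc of radius $R$ about the origin is within distance $K$
of $f(V(G))$. No bound on the degrees or on the number of vertices is assumed.

\subsection{Crofton weights}
Let $Q$ be a finite set in general position on a Busemann surface. In
\cite{Al,ChChNa}, every bipartition of $Q$ by a line receives a weight: the
length of the two inner bitangent segments of the two convex hulls, minus the
length of the hull edges that face each other. These weights are nonnegative, and
the weights of the bipartitions separating $p$ from $q$ add up to $2d(p,q)$. For
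points in convex position, a weight is the sum of the diagonals of a quadrangle
minus the sum of two opposite sides. We will use this four-term expression, and
we prove below everything that we need about it.

\subsection{Two probabilistic tools}\label{sec:tools}
Both tools can be found in \cite{AlSp}. The {\it bounded differences inequality}
says that if a function of $n$ independent variables changes by at most $D$ when
one variable changes, then it exceeds its mean by $a$ with probability at most
$\exp(-a^2/(2nD^2))$. The {\it Lov\'asz local lemma} concerns events that are
each determined by finitely many of a family of independent variables. If each
event has probability at most $p$ and shares variables with at most $d$ others,
and if $ep(d+1)\le1$, then some outcome avoids all the events. By compactness,
this holds for countably many events when every variable takes finitely many
values.

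\subsection{Main results}

We can now state our results.

\begin{theorem}\label{th:unweighted}
There exist a graph $G$ of bounded degree with vertex set $\ZZ^2$ and a constant
$K$ which satisfy {\rm(\ref{eq:main})}.
\end{theorem}

\begin{theorem}\label{th:lower}
There is an absolute constant $c>0$ such that, for every $h$ and every
$R\ge R_0(h)$, each $(K,R)$-model without a $K_h$ minor has $K\ge c\log R$. In
particular, this holds for planar models.
\end{theorem}

\begin{theorem}\label{th:grid}
The edges of the square grid on $\ZZ^2$ can be given weights in $[\frac12,12]$ so
that {\rm(\ref{eq:main})} holds for some constant $K$.
\end{theorem}

\begin{corollary}\label{cor:coarse}
Some graph of bounded degree is quasi-isometric to the square grid but has no
additive quasi-isometry to a planar graph, nor to any graph that excludes a
finite minor.
\end{corollary}

We have not tried to optimize the constants, and we do not know whether planar
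models can attain $K=O(\log R)$. Section \ref{sec:crofton} contains the two
Crofton formulas behind Theorems \ref{th:lower} and \ref{th:grid}. Section
\ref{sec:networks} contains the multiscale construction behind Theorem
\ref{th:unweighted}. The proofs are assembled in Section \ref{sec:main}.

\section{Crofton formulas for graphs (after R. Alexander)}\label{sec:crofton}

\subsection{Integral Crofton weights}

Let $(G,f)$ be a $(K,R)$-model. For each point $P$ of the disc fix a vertex $[P]$
with $|f([P])-P|\le K$. Then
\begin{equation}\label{eq:3K}
\bigl|\,d_G([P],[P'])-|P-P'|\,\bigr|\le 3K.
\end{equation}

Let $S$ be an axis-parallel square of large side $\ell$ in the disc. Define the
integer $k$ by $4\ell\le2^k<8\ell$ and put $n=2^{\lceil 3k/4\rceil}$. Let
$P_0,\dots,P_n$ and $P'_0,\dots,P'_n$ divide the left and the right side of $S$,
from bottom to top, into $n$ equal parts. The spacing $\ell/n$ is of order
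$\ell^{1/4}$. Put $a_i=[P_i]$ and $b_j=[P'_j]$. To the class of lines that enter
$S$ between $P_i$ and $P_{i+1}$ and leave it between $P'_j$ and $P'_{j+1}$ we give
the Crofton weight
$$\nu(i,j)=d_G(a_i,b_{j+1})+d_G(a_{i+1},b_j)-d_G(a_i,b_j)-d_G(a_{i+1},b_{j+1}).$$
We regard $\nu$ as a signed measure on $\{0,\dots,n-1\}^2$. Call $S$ {\it flat}
if, for all $i,j$, some shortest $(a_i,b_{j+1})$-path meets some shortest
$(a_{i+1},b_j)$-path.

\begin{lemma}[Crofton formula]\label{lem:crofton}
For $i<i'$ and $j<j'$,
$$\nu\bigl([i,i')\times[j,j')\bigr)
=d_G(a_i,b_{j'})+d_G(a_{i'},b_j)-d_G(a_i,b_j)-d_G(a_{i'},b_{j'}).$$
If $S$ is flat, then all $\nu(i,j)$ are nonnegative integers.
\end{lemma}

\begin{proof}
The sum telescopes. If the two shortest paths share a vertex, exchanging their
final parts there gives an $(a_i,b_j)$-walk and an $(a_{i+1},b_{j+1})$-walk of the
same total length. Hence $\nu(i,j)\ge0$.
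\end{proof}

Define $\nu_0$ in the same way from the Euclidean distances $|P_i-P'_j|$. Each
$\nu_0(i,j)$ is the integral of $\ell^2(\ell^2+(y-y')^2)^{-3/2}$ over a square of
side $\ell/n$ on which $|y-y'|\le\ell$. Therefore
\begin{equation}\label{eq:nu0}
\ell/(3n^2)\le\nu_0(i,j)\le\ell/n^2 .
\end{equation}
The next proof is Hal\'asz's Riesz product argument \cite{Ha}, applied to $\nu$
and $\nu_0$.

\begin{lemma}\label{lem:discrepancy}
If $S$ is flat and $\ell$ is large enough, then $K\ge c_1\log\ell$, where $c_1>0$
is an absolute constant.
\end{lemma}

\begin{proof}
We may assume $12K\le\ell$. By Lemma \ref{lem:crofton}, (\ref{eq:3K}), and
(\ref{eq:nu0}), the total mass of $\nu_0$ is at most $\ell$ and that of $\nu$ is
at most $2\ell$. Put $E(i,j)=d_G(a_i,b_j)-|P_i-P'_j|$, so that $|E|\le3K$. Let
$\avg$ denote the average over $\{0,\dots,n-1\}^2$.

For dyadic intervals of integers $I,J$, let $h_{I\times J}$ be the function equal
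to $1$ on the lower left and upper right quarters of $I\times J$, to $-1$ on the
other two quarters, and to $0$ elsewhere. Lemma \ref{lem:crofton} gives
\begin{equation}\label{eq:haar}
\avg(Eh_{I\times J})=\frac1{n^2}\sum_{(i,j)}(\nu_0-\nu)
\bigl([i,i+\tfrac{|I|}2)\times[j,j+\tfrac{|J|}2)\bigr),
\end{equation}
where $(i,j)$ runs over the lower left quarter of $I\times J$.

For each of the $M$ integers $p\in[k/3,2k/3]$, consider the $2^k$ dyadic boxes
with $|I|=n2^{-p}$ and $|J|=n2^{p-k}$. Since $\nu$ is nonnegative and integral,
it vanishes on at least half of them. On such a box, (\ref{eq:nu0}) shows that
(\ref{eq:haar}) is at least
$\frac{2^{-k}}4\cdot\frac{2^{-k}\ell}{12}\ge\frac{2^{-k}}{384}$. Hence, for a
suitable choice of signs, the sum $\chi_p=\sum\pm h_{I\times J}$ over all $2^k$
boxes satisfies $\avg(E\chi_p)\ge1/768$.

Let $p_1<\dots<p_s$ with $s\ge2$, and put $g=p_s-p_1$. The product
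$\chi_{p_1}\cdots\chi_{p_s}$ has the form $\sum\pm h_{I\times J}$, over the boxes
with $|I|=n2^{-p_s}$ and $|J|=n2^{p_1-k}$. So its average is $0$, and
(\ref{eq:haar}) gives
$$|\avg(E\chi_{p_1}\cdots\chi_{p_s})|\le\tfrac14\,2^{-k-g}\cdot3\ell\le2^{-g}.$$
Let $\eta=1/3072$. The function $\Psi=\prod_p(1+\eta\chi_p)$ is positive and has
average $1$. Expanding it and grouping the terms by $p_1$ and $g$, we obtain
$$6K\ge\avg\bigl(E(\Psi-1)\bigr)
\ge\frac{\eta M}{768}-M\eta^2\sum_{g\ge1}2^{-g}(1+\eta)^{g-1}
\ge\frac{\eta M}{1536}.$$
Since $M\ge k/3-1$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:flat}
For every $h$ there is $\rho>0$ with the following property. If $R$ is large
enough in terms of $h$, $K\le\log R$, and $G$ has no $K_h$ minor, then the disc
contains a flat square of side $\rho R$.
\end{lemma}

\begin{proof}
Every polygonal arc from $P$ to $P'$ in the disc has a {\it shadow}, that is, a
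walk from $[P]$ to $[P']$ whose image under $f$ follows the arc within distance
$6K$. To get it, sample the arc at steps of length at most $1$ and join the
corresponding vertices by shortest paths. Also, every vertex $v$ of a shortest
$([P],[P'])$-path satisfies
\begin{equation}\label{eq:ellipse}
|f(v)-P|+|f(v)-P'|\le|P-P'|+7K.
\end{equation}
In particular $|f(v)-P|(1-\cos\phi)\le7K$, where $\phi$ is the angle between
$f(v)-P$ and $P'-P$.

Fix a polygonal drawing of $K_h$ in the open unit disc with finitely many
crossings. After local changes, each crossing is the centre of an axis-parallel
square $S$ of side $\rho$, the concentric squares $3S$ are disjoint and lie in
the disc, and inside $3S$ the drawing consists of the two diagonals of $S$,
prolonged horizontally by four segments. Dilate the drawing by $R$, and suppose
that none of the squares is flat.

In each square choose $i,j$ and disjoint shortest paths $\pi$ from $a_i$ to
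$b_{j+1}$ and $\pi'$ from $a_{i+1}$ to $b_j$. Tilt the four horizontal segments,
keeping their outer ends, so that the lower ones end at $P_i,P'_j$ and the upper
ones at $P_{i+1},P'_{j+1}$. Two segments on the same side remain at distance at
least $\ell/n$, which is much larger than $K$. Now replace the diagonals by $\pi$
and $\pi'$, and all other arcs of the drawing by their shadows.

By (\ref{eq:ellipse}), the image of $\pi$ stays in $2S$. The segment
$P_iP'_{j+1}$ has slope at most $1$ in absolute value, so every vertex of $\pi$
is either within $O(K)$ of an end of this segment, or lies between the lines
through the vertical sides of $S$, farther than $6K$ from both. Hence the only
shadows that $\pi$ can meet are the two attached to it, and the same holds for
$\pi'$. So the walks representing two edges of $K_h$ can meet only within
distance $O_h(K)$ of a common end. Shorten each walk to a path and delete one
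edge of this path between the neighbourhoods of its two ends. The half-paths at
each vertex of $K_h$ then form the branch sets of a $K_h$ minor of $G$, a
contradiction.
\end{proof}

\subsection{Diffuse Crofton weights}\label{sec:diffuse}

Let $(\alpha_i)_{i\in\ZZ}$ be a sequence in $[1/\sqrt2,\sqrt2]$. We define a
weighted planar graph $T$ by starting from the square grid. A horizontal edge
between the abscissas $i$ and $i+1$ has weight $\alpha_i$, and a vertical edge
between the ordinates $j$ and $j+1$ has weight $\alpha_j$. We add the centre of
each cell and join it to the four corners by edges of weight $1/\sqrt2$.

For $\theta\in[0,\sqrt2]$, let $\Phi^\pm_\theta:\ZZ^2\to\RR$ vanish at the
origin, increase by $\min(\theta,\alpha_i)$ from $(i,j)$ to $(i+1,j)$, and
increase by $\pm\min(\sqrt2-\theta,\alpha_j)$ from $(i,j)$ to $(i,j+1)$. For
almost all $\theta$, the function $H^\pm_\theta=\partial_\theta\Phi^\pm_\theta$
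takes integer values. Its level cuts play the role of a family of parallel lines.

\begin{proposition}[Crofton formula]\label{prop:grid}
Let $u,v\in\ZZ^2$, and let $I$ and $J$ index the columns and the rows of cells
lying between them. Then
\begin{align*}
d_T(u,v)&=\max_{0\le\theta\le\sqrt2}\Bigl(\sum_{i\in I}\min(\theta,\alpha_i)
+\sum_{j\in J}\min(\sqrt2-\theta,\alpha_j)\Bigr)\\
&=\frac12\sum_\pm\int_0^{\sqrt2}|H^\pm_\theta(u)-H^\pm_\theta(v)|\,d\theta .
\end{align*}
\end{proposition}

\begin{proof}
Denote the two sums in the first line by $A_1(\theta)$ and $A_2(\theta)$. Extend
$\Phi^\pm_\theta$ to each centre by averaging over the four corners. The
extension is $1$-Lipschitz on $T$, whence $d_T(u,v)\ge A_1+A_2$ for every
$\theta$.

The function $A_1+A_2$ is concave on $\RR$, nondecreasing for $\theta\le0$, and
nonincreasing for $\theta\ge\sqrt2$. Let $\theta\in[0,\sqrt2]$ maximize it. The
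signs of its one-sided derivatives give
\begin{align*}
\#\{i\in I:\alpha_i>\theta\}&\le\#\{j\in J:\alpha_j\ge\sqrt2-\theta\},\\
\#\{j\in J:\alpha_j>\sqrt2-\theta\}&\le\#\{i\in I:\alpha_i\ge\theta\}.
\end{align*}
So there are sets $I'\subseteq I$ and $J'\subseteq J$ of equal size such that
$\alpha_i\ge\theta$ on $I'$, $\alpha_i\le\theta$ on $I\setminus I'$, and likewise
for $J'$ with $\sqrt2-\theta$. Take a monotone path from $u$ to $v$ that crosses
the $r$th column of $I'$ and the $r$th row of $J'$ together, through a centre,
for every $r$, and otherwise uses grid edges. A diagonal step costs
$\theta+(\sqrt2-\theta)$, so this path has weight $A_1(\theta)+A_2(\theta)$.

Finally, $A_1-A_2$ is monotone and $A_1(0)=A_2(\sqrt2)=0$. Thus the total
variations of $A_1+A_2$ and $A_1-A_2$ on $[0,\sqrt2]$ add up to
$2\max(A_1+A_2)$. This is the second equality.
\end{proof}

It remains to distribute the lines as in the Euclidean plane. Put
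$\gamma(s)=\sqrt2-s/\sqrt{1+s^2}$, and let $\|y\|$ be the distance from $y$ to
$\ZZ$.

\begin{lemma}\label{lem:rotation}
If $\alpha_i=\gamma(2\|i\sqrt2\|)$, then $d_T(u,v)=|u-v|+O(1)$ for all
$u,v\in\ZZ^2$.
\end{lemma}

\begin{proof}
Let $X(\theta)=\int_0^1\min(\theta,\gamma(s))\,ds$. Differentiating in $\theta$,
we find that $X(\theta)=\theta$ for $\theta\le1/\sqrt2$ and
$X(\theta)=(1-(\sqrt2-\theta)^2)^{1/2}$ for $\theta\ge1/\sqrt2$. Hence
$(X(\theta),X(\sqrt2-\theta))$ traces the positive quarter of the unit circle.

The $1$-periodic function $y\mapsto\min(\theta,\gamma(2\|y\|))$ is continuous and
has mean $X(\theta)$. Its derivative has bounded variation, uniformly in
$\theta$, so its Fourier coefficients are $O(r^{-2})$. Summing geometric series,
we get for every interval of integers $I$
$$\Bigl|\sum_{i\in I}\min(\theta,\alpha_i)-|I|X(\theta)\Bigr|
=O\Bigl(\sum_{r\ge1}\frac1{r^2\|r\sqrt2\|}\Bigr).$$
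Since $\|r\sqrt2\|\ge1/(3r)$, the points $r\sqrt2$ with $0\le r\le2^p$ are
$2^{-p}/3$-separated modulo $1$. So the terms with $2^{p-1}<r\le2^p$ contribute
$O(p2^{-p})$, and the series converges. By Proposition \ref{prop:grid},
$$d_T(u,v)=\max_\theta\bigl(|I|X(\theta)+|J|X(\sqrt2-\theta)\bigr)+O(1)
=\sqrt{|I|^2+|J|^2}+O(1),$$
as claimed.
\end{proof}

\section{Networks and double covers}\label{sec:networks}

We now build a sparse non-planar graph with integer weights that is almost
Euclidean in all directions of slope at most $1$. We descend from large scales to
small ones, and at scale $j$ the weights lie in $2^{-j}\ZZ$. A double cover
doubles the unit of weight at almost no cost in distances, but it also doubles
the number of edges. We compensate by letting many edges with well-separated
directions share a trunk. A path which uses a trunk to pass from one edge to
another must change direction, and this costs more than it can gain from rounding
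errors.

\subsection{Networks and slack}

Write points of the plane as $z=(t,x)$ and call $t$ the {\it time}. A {\it
network} is a directed multigraph with weights $\omega(e)$, whose vertices are
placed at points of the plane, not necessarily distinct, and whose edges go
forward in time. We view an edge $e$ as a straight segment, with a length $|e|$,
a slope, and a duration $\dur(e)$. Its weight is spread uniformly along it.
Crossings of edges are not vertices.

Put $L(s)=\sqrt{1+s^2}$, so that $0<L''\le1$, and let $n_s=(1,s)/L(s)$. A segment
of slope $s$ and duration $1$ is longer than its projection on $n_q$ by
$$\beta(s,q)=L(s)-\langle n_q,(1,s)\rangle=L(s)-L(q)-L'(q)(s-q).$$
For $|s|\le3$ and $q\in\RR$ we have, with an absolute constant $c_2>0$,
\begin{equation}\label{eq:beta}
\beta(s,q)\ge c_2\min\{(s-q)^2,1\},\qquad
\beta(s,q)=\tfrac12L''(q)(s-q)^2+O(|s-q|^3).
\end{equation}
Fix an absolute constant $C_0$ such that $|s-q|>C_0w$ implies
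$\beta(s,q)\ge3w^2$ whenever $|s|\le3$ and $w$ is small.

Let $m$ be a large power of $2$ and let $B=m^5$. In this section the constants in
$O(\cdot)$ are absolute, and those in $O_m(\cdot)$ depend only on $m$. For
$j\ge-1$, the units of weight, slope, height, and time at scale $j$ are
$$\eps_j=2^{-j},\qquad w_j=B^{-j-1},\qquad \mu_j=\eps_j/w_j,\qquad
\tau_j=B\eps_j/w_j^2 .$$
Note that $\mu_j/\tau_j=w_{j+1}$, $\ \mu_{j+1}/\mu_j=B/2$, and
$\tau_{j+1}/\tau_j=B^2/2$. A {\it slot} of scale $j$ is a time interval between
two consecutive multiples of $\tau_j/m$.

For $\xi\in[0,1]$ and $r\in\ZZ$, put $\kappa_r(\xi)=\xi-\frac12$ if $r$ is even
and $\kappa_r(\xi)=0$ if $r$ is odd. Let
$$\psi(\xi,y)=\min_{r\in\ZZ}\bigl(\tfrac12(r-y)^2+\kappa_r(\xi)\bigr).$$
This function is even and $2$-periodic in $y$, and $|\psi|\le\frac12$. For
$y\in[0,1]$, the minimum is attained at $r=0$ if $\xi\le1-y$ and at $r=1$
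otherwise. Therefore
\begin{equation}\label{eq:meanzero}
\int_0^1\psi(\xi,y)\,d\xi
=\tfrac12(1-y)y^2-\tfrac12y(1-y)+\tfrac12y(1-y)^2=0,
\end{equation}
and the integral vanishes for all real $y$. So we can define a function
$U_j(t,q)$ which is $\tau_j$-periodic in $t$, is affine in $t$ on each slot, and
satisfies
$$U_j(\xi\tau_j,q)=L''(q)\,w_j^2\tau_j\int_0^\xi\psi(\xi',q/w_j)\,d\xi'
\qquad\text{for }\xi=0,\tfrac1m,\dots,1.$$
Put $V_j=\sum_{i\ge j}U_i$. Then $|V_j|\le B\eps_j$. As a function of $t$, $V_j$
is $w_j^2$-Lipschitz, is affine on each slot of scale $j$, and agrees with
$V_{j+1}$ on $\tau_j\ZZ$.

Let $\pi$ be a directed path from $z=(t,x)$ to $z'=(t',x')$. Its {\it slack} at
scale $j$ in the direction $q$ is
$$\sigma_j(\pi,q)=\omega(\pi)-\langle n_q,z'-z\rangle-V_j(t',q)+V_j(t,q).$$
Slack is additive under concatenation. The aim of this section is the following
statement.

\begin{proposition}\label{prop:networks}
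If $m$ is large enough, there are constants $D,F,N$ such that, for all integers
$0\le j\le k$, some network $G_j$ without isolated vertices has the following
properties.
\begin{itemize}
\item[(a)] The degrees are at most $D$ and the weights lie in $\eps_j\ZZ$. Every
edge $e$ has slope at most $2+6w_j$ in absolute value,
$\tau_j/(2m)\le\dur(e)\le2\tau_j/m$, and
$\bigl|\omega(e)-|e|\bigr|\le w_j^2\dur(e)$.
\item[(b)] Every vertex has an integer {\em type} $r$ such that its time lies in
$(r+m\ZZ)\tau_{j-1}$ and the slopes of its edges are within $6w_j$ of $rw_j$.
\item[(c)] For $t\in\tau_{j-1}\ZZ$ and $a,b\in\ZZ$, at most $N$ edges with slope
in $[aw_j,(a+1)w_j]$ meet the segment $\{t\}\times[b\mu_{j-1},(b+1)\mu_{j-1}]$.
\item[(d)] $\sigma_j(\pi,q)\ge-m\eps_j$ for every $q\in\RR$ and every directed
path $\pi$, even if $\pi$ begins or ends inside an edge.
\item[(e)] For each integer $r$ with $|rw_j|\le2$ and each
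$z\in\tau_j\ZZ\times w_j\tau_j\ZZ$ there is a distinguished vertex, called a
{\em port}, of type $r$ and of degree at most $D/2$. It is placed at
$z+h(1,rw_j)+(0,\delta)$, where $0\le h<m\tau_{j-1}$ and $0\le\delta<\mu_j$.
Suppose that $u,v$ are ports of the same type $r$, and that the segment $uv$ has
duration in $[8\tau_j,\tau_{k+1}]$ and a slope $q$ with $|q-rw_j|\le w_j$ and
$|q|\le2-2w_j$. Then some directed path from $u$ to $v$ has weight at most
$|v-u|+F\eps_j$.
\end{itemize}
\end{proposition}

We fix $k$ and descend from $j=k$ to $j=0$. We start from the empty network
$G_{k+1}$, for which (e) will not be needed. The constant $m$ is chosen first,
then $D$ and $F$, and finally $N$. From now on $G_{j+1}$ is given, and we write
$\eps,w,\mu,\tau$ for $\eps_j,w_j,\mu_j,\tau_j$. Thus
$$w\mu=\eps,\qquad w^2\tau=m^5\eps,\qquad w^3\tau\le\eps,\qquad
w_{j+1}\tau=\mu,\qquad w_{j+1}^2\tau=\eps/B.$$

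To {\it move} a vertex $v$ by a vector $\Delta$ {\it with reference slope} $s$,
we translate $v$ by $\Delta$ and choose a number $g(v)$ within $\eps$ of
$\langle n_s,\Delta\rangle$. We add $g(v)$ to the weights of the edges entering
$v$ and subtract it from those leaving $v$. Paths passing through $v$ keep their
weights, and $g(v)$ can be prescribed modulo $\eps$.

\subsection{Covers, ramps, and hubs}

Replace each vertex $v$ of $G_{j+1}$ by two vertices $(v,0),(v,1)$ at the same
place. For each edge $uv$ of weight $\omega$ and each $i\in\{0,1\}$, join $(u,i)$
to $(v,i')$, where $i'\equiv i+\omega/\eps_{j+1}\pmod2$. Give this edge the
weight $\omega+(i-i')\eps_{j+1}$, which lies in $\eps\ZZ$. Paths lift to this
{\it cover} and project from it, and their weights change by less than $\eps$.

Assign the {\it direction} $rw_{j+1}$ to both copies of each port of type $r$ of
$G_{j+1}$. At each point of $\tau\ZZ\times w\tau\ZZ$, add a {\it new port} of
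direction $rw$ for each integer $r$ with $|rw|\le2$. Join two vertices that have
directions by an edge $e$, called a {\it ramp}, whenever
$0<\dur(e)\le20\tau_{j+1}$ and the slope of $e$ is within $3w$ of both
directions. The weight of a ramp is $|e|+m^2\eps\dur(e)/\tau$, rounded up to
$\eps\ZZ$. Let $G^+$ be the resulting network. We call its vertices {\it old};
their times lie in $\tau\ZZ$.

By the placement of the ports, each vertex receives $O_m(1)$ ramps. We choose
$D\ge2m$ so that this number is at most $D/2$. Likewise, only $O_m(1)$ ramps have
their slope in a given interval of length $O(w)$ and meet a given vertical
segment of length $O(w\tau)$. We take $N$ larger than this number.

Subdivide the edges of $G^+$ at all times in $\tau\ZZ$. For $t\in\tau\ZZ$ and
$b,l\in\ZZ$, consider the subdivision vertices in $\{t\}\times[b\mu,(b+1)\mu)$
that lie on edges with slope in $[lw/m,(l+1)w/m)$. By (c) for $G_{j+1}$, there
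are $O(BN/m)$ of them. Number them $1,2,\dots$, and move each of them to
$(t,b\mu)$ with the slope of its edge as reference slope. Since the edges of
$G^+$ have weights in $\eps\ZZ$, we can do this so that all pieces have weights
in $\eps\ZZ$.

Now identify two subdivision vertices if they have the same $t$, the same $b$,
the same $\lfloor l/m\rfloor$, the same $l$ modulo $3$, and the same number. The
classes are called {\it hubs}, and we denote the new network by $\Gamma$. A hub
has at most $m$ members, and their reference slopes differ pairwise by more than
$2w/m$. For given $t$, $b$, and $\lfloor l/m\rfloor$ there are $O(BN/m)$ hubs.

Each edge $e$ of $\Gamma$ has duration $\tau$ and comes from an edge of $G^+$,
its {\it parent}. The slopes of $e$ and of its parent differ by at most
$\mu/\tau=w_{j+1}$. By (a) for $G_{j+1}$ and (\ref{eq:beta}),
\begin{equation}\label{eq:weights}
\omega(e)=\begin{cases}
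|e|+m^2\eps+O(\eps)&\text{if the parent is a ramp,}\\
|e|+O(\eps)&\text{otherwise.}
\end{cases}
\end{equation}

\begin{lemma}\label{lem:hubs}
For every $q$, every directed path $\pi$ between vertices of $\Gamma$ satisfies
$\sigma_{j+1}(\pi,q)\ge-(m/2+O(1))\eps$.
\end{lemma}

\begin{proof}
Call an edge of $\Gamma$ {\it near} if its parent is not a ramp and has slope
within $w/m$ of $q$. Call it {\it far} otherwise. Along an edge, $V_{j+1}$
changes by at most $\eps$. So by (\ref{eq:weights}), a piece of a ramp has slack
at least $(m^2-O(1))\eps$. Any other far edge has slope at distance at least
$w/(2m)$ from $q$, and by (\ref{eq:beta}) and (\ref{eq:weights}) its slack is at
least $(c_2m^3/4-O(1))\eps$. In both cases the slack is at least $m\eps$.

At most one member of a hub has reference slope within $w/m$ of $q$. Hence a run
of consecutive near edges uses none of the identifications. It comes from a path
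in the cover, which projects to a path of $G_{j+1}$, possibly with ends inside
edges. By (d), the projection has slack at least $-m\eps/2$. Passing to the cover
changes the slack by $O(\eps)$. Moving an end of the run changes it by
$O(\eps+w\mu)=O(\eps)$, because the reference slope is within $w$ of $q$. So
every run has slack at least $-(m/2+O(1))\eps$. Each maximal run of $\pi$ except
the first is preceded by a far edge, which pays for it.
\end{proof}

\subsection{Trunks and bridges}

Let $e$ be an edge of $\Gamma$ of slope $s$, starting at time $t_0$. Choose
consecutive integers $r$ (even) and $r'$ (odd) with $s/w$ between them, and put
$y=|s/w-r|$. Join the ends of $e$ by the broken line that has slope $rw$ for a
time $(1-y)\tau$, and then slope $r'w$ for a time $y\tau$. When its slope at time
$t_0+\xi\tau$ is $pw$, we {\it charge} it at the rate
$$L(pw)+L''(pw)\,w^2\kappa_p(\xi).$$
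For every $q$,
\begin{equation}\label{eq:rate}
\beta(pw,q)+L''(pw)\,w^2\kappa_p(\xi)\ \ge\ L''(q)\,w^2\psi(\xi,q/w)-O(w^3).
\end{equation}
Indeed, this follows from (\ref{eq:beta}) if $|pw-q|\le C_0w$, and from
$\beta(pw,q)\ge3w^2$ otherwise. For $q=s$, the integer $p$ attains the minimum in
the definition of $\psi$, so the two sides of (\ref{eq:rate}) agree up to
$O(w^3)$. By (\ref{eq:meanzero}), the total charge of the broken line is
therefore $|e|+O(\eps)$.

The {\it route} of $e$ is the path with $m$ straight edges whose vertices are the
points of the broken line at the times $t_0+i\tau/m$. One of its edges, in a slot
containing the corner, is designated as the {\it bridge}. Each other edge gets
its charge as its weight. The bridge gets the weight that makes the total equal
to $\omega(e)$. By (\ref{eq:weights}), this exceeds the charge of its slot by an
amount between $-O(\eps)$ and $(m^2+O(1))\eps$.

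Replace every edge of $\Gamma$ by its route. If two routes leave the same hub
with the same $r$, identify their parts before the bridges, as far as both
extend. The positions and the weights agree there. Do the same with the parts
after the bridges of routes that enter the same hub with the same $r'$. We call
these parts at hubs {\it trunks}. Nothing is identified at old vertices. Let
$\Gamma'$ be the resulting network.

Old vertices keep their degrees, and the other vertices of $\Gamma'$ have degree
at most $2m$. In each slot, the charge differs from the length of the broken line
by at most $\frac12w^2\tau/m$, and this length exceeds that of the chord by at
most $\frac18w^2\tau/m$. Hence every edge $e$ of $\Gamma'$ satisfies
\begin{equation}\label{eq:threequarters}
\bigl|\omega(e)-|e|\bigr|\le\tfrac34w^2\dur(e).
\end{equation}
The slopes along a route are within $w$ of the slope of the replaced edge. So
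every vertex $v$ of $\Gamma'$ can be given a type $r(v)\in\ZZ$ such that its
edges have slopes within $5w$ of $r(v)w$. For a new port of direction $rw$ we
take $r(v)=r$.

\begin{lemma}\label{lem:trunks}
For every $q$, every directed path $\pi$ between vertices of $\Gamma'$ satisfies
$\sigma_j(\pi,q)\ge-(m/2+O(1))\eps$.
\end{lemma}

\begin{proof}
Integrating (\ref{eq:rate}) over whole slots shows that every subpath of a route
has slack at least $-O(\eps)$. Between two consecutive times in $\tau\ZZ$, a
directed path uses exactly one bridge, and it follows the route of that bridge.
So $\pi$ consists of a sequence of whole routes and at most two subpaths of
routes. The whole routes correspond to a path of $\Gamma$ of the same weight, and
$V_j=V_{j+1}$ at its ends. Now apply Lemma \ref{lem:hubs}.
\end{proof}

\begin{lemma}\label{lem:count}
For every $t\in\RR$, only $O(BN/m)$ edges of $\Gamma'$ have their slope in a
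given interval of length $w$ and meet a given vertical segment of length $\mu$ at
time $t$.
\end{lemma}

\begin{proof}
Such an edge lies on the route of an edge $e$ of $\Gamma$ whose time interval
$[t_0,t_0+\tau]$ contains $t$, and whose slope is confined to an interval of
length $O(w)$. There are at most two choices of $t_0$. Pieces of ramps contribute
$O(N)$ edges, so we may ignore them.

Suppose that the edge precedes the bridge; the case when it follows the bridge is
symmetric. Its slope is one of $O(1)$ multiples of $w$, and for each of them the
tail of $e$ is confined to a vertical segment of length $\mu$. This leaves
$O(BN/m)$ possible hubs, each with one outgoing trunk of that slope. If instead
the tail is an old vertex, then (b) for $G_{j+1}$ shows that the parent of $e$
has slope within $6w_{j+1}$ of $(t_0/\tau+m\ZZ)w_{j+1}$. This leaves $O(B/m)$
slope intervals of length $w_{j+1}$, and by (c) each contributes $O(N)$ edges.

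Suppose now that the edge is the bridge. Then the corner lies in a slot
containing $t$, which confines the slope of $e$ to $O(1)$ intervals of length
$w/m$. So the slope of the parent again lies in one of $O(B/m)$ intervals of
length $w_{j+1}$. If the tail of $e$ is fixed and its slope varies by
$O(w_{j+1})$, the route moves vertically by $O(w_{j+1}\tau)=O(\mu)$. Hence, for
each of these intervals, the parent meets a prescribed vertical segment of length
$O(\mu)$ at time $t_0$. By (c), there are $O(N)$ such parents.
\end{proof}

\subsection{Scattering the vertices}

We obtain $G_j$ from $\Gamma'$ by moving each vertex $v$, with reference slope
$r(v)w$, by the vector
$$\Delta(v)=h(v)\,(1,r(v)w)+(0,\delta(v)).$$
Here $h(v)=(r(v)\bmod m)\,\tau_{j-1}$, and $\delta(v)$ is one of the $B/2$
multiples of $\mu_{j-1}$ in $[0,\mu)$, to be chosen below. The ports of $G_j$ are
the new ports.

We prescribe the numbers $g(v)$ modulo $\eps$ so that all weights lie in
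$\eps\ZZ$. To do so, take $g(v)\in\eps\ZZ$ at the vertices of $\Gamma$, and
determine $g$ along each route from both ends towards the bridge. This is
consistent on the trunks. The weight of the bridge then lies in $\eps\ZZ$ because
that of the whole route does.

We have $w\,h(v)\le\mu$ and $w^2h(v)\le\eps$. So the move changes $V_j$ at $v$ by
at most $\eps$, and (\ref{eq:beta}) gives
\begin{equation}\label{eq:gauge}
g(v)=\langle n_q,\Delta(v)\rangle+O(\eps)\qquad\text{whenever }q=r(v)w+O(w).
\end{equation}
The ends of an edge stay within vertical distance $O(\mu)$ of its former line.
Hence its slope changes by $O(mw/B)$. Applying (\ref{eq:gauge}) with $q$ equal to
the former slope, we see that $\omega(e)-|e|$ changes by $O(\eps)$. Together with
(\ref{eq:threequarters}), this proves (a), (b), and the assertions of (e) on the
types, degrees, and places of the ports, for any choice of the $\delta(v)$. The
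next three lemmas complete the proof of Proposition \ref{prop:networks}.

\begin{lemma}
If $N$ is large enough, the numbers $\delta(v)$ can be chosen so that {\rm(c)}
holds.
\end{lemma}

\begin{proof}
Choose them independently and uniformly. Fix $t,a,b$ as in (c), and call an edge
a {\it candidate} if it is counted in (c) for some choice. In $\Gamma'$, a
candidate has slope $aw+O(w)$. Moreover, it passes within $O(\mu)$ of a
prescribed point, either at time $t$ or at the last slot boundary before $t$. By
Lemma \ref{lem:count}, there are $O(BN/m)$ candidates.

The height of a candidate at time $t$ is a fixed convex combination of the
heights of its ends. Condition on the end with the smaller coefficient. Then at
most three values of $\delta$ at the other end put this height in
$[b\mu_{j-1},(b+1)\mu_{j-1}]$. So each candidate is counted with probability at
most $6/B$. The expected count is $O(N/m)$, which is at most $N/2$ for large $m$.

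The count depends on $O_m(N)$ variables, and each of them changes it by at most
$D$. By the bounded differences inequality, it exceeds $N$ with probability at
most $\exp(-c_3N)$, where $c_3>0$ depends only on $m$. Each vertex is an end of a
candidate for only $O_m(1)$ triples $(t,a,b)$. So each of these bad events shares
variables with $O_m(N)$ others, and the local lemma applies when $N$ is large.
\end{proof}

\begin{lemma}
$G_j$ satisfies {\rm(d)}.
\end{lemma}

\begin{proof}
First let $\pi$ join two vertices. By (a), an edge $e$ whose slope differs from
$q$ by more than $C_0w$ has slack at least $(3w^2-w^2-w^2)\dur(e)\ge m^4\eps/2$.
By (\ref{eq:gauge}), a run of other edges has the same slack as in $\Gamma'$, up
to $O(\eps)$. By Lemma \ref{lem:trunks}, this slack is at least
$-(m/2+O(1))\eps$. As before, each maximal run except the first is paid for by
the preceding edge. Hence $\sigma_j(\pi,q)\ge-(m/2+O(1))\eps$.

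The time interval of an edge differs from a slot by at most $m\tau_{j-1}$ at each
end. So slack accumulates along an edge affinely, up to an error $O(\eps)$. If
$\pi$ begins or ends inside an edge, we can therefore complete or delete each
partial edge while increasing the slack by at most $O(\eps)$. The same bound thus
holds for all paths, and it is at least $-m\eps$ for large $m$.
\end{proof}

\begin{lemma}\label{lem:ports}
If $F$ is large enough, $G_j$ satisfies {\rm(e)}.
\end{lemma}

\begin{proof}
Let $u,v,r,q$ be as in (e), and let $u_0,v_0$ be the places of $u,v$ in $G^+$.
The slope $q_0$ of $u_0v_0$ is within $w/2$ of $q$. A path from $u_0$ to $v_0$ in
$G^+$ gives a path from $u$ to $v$ in $G_j$, and its weight changes by
$g(v)-g(u)$. By (\ref{eq:gauge}),
$$|v_0-u_0|+g(v)-g(u)=\langle n_{q_0},v-u\rangle+O(\eps)\le|v-u|+O(\eps).$$
So it suffices to find in $G^+$ a path of weight at most
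$|v_0-u_0|+(F/2+O_m(1))\eps$.

If the duration of $u_0v_0$ is at most $20\tau_{j+1}$, a single ramp is such a
path. This is always the case when $j=k$. Otherwise, choose $r'$ with
$|r'w_{j+1}-q_0|\le w_{j+1}/2$. There are ports $u',v'$ of $G_{j+1}$ of type $r'$
within vertical distance $w_{j+1}\tau_{j+1}$ of the segment $u_0v_0$, such that
$u_0u'$ and $v'v_0$ have durations in $[\tau_{j+1},4\tau_{j+1}]$.

The segment $u'v'$ has duration in $[12\tau_{j+1},\tau_{k+1}]$, and its slope is
within $w_{j+1}/6$ of $q_0$. So (e) for $G_{j+1}$ gives a path from $u'$ to $v'$
of weight at most $|v'-u'|+F\eps/2$. Lift it to the cover. The slopes of $u_0u'$
and $v'v_0$ are within $w_{j+1}$ of $q_0$, so ramps join $u_0$ and $v_0$ to the
ends of the lift. The weight of each of these ramps exceeds its length by
$O_m(\eps)$. Finally, by (\ref{eq:beta}), the polygonal line $u_0u'v'v_0$ has
length at most $|v_0-u_0|+O(w_{j+1}^2\tau_{j+1})=|v_0-u_0|+O_m(\eps)$.
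\end{proof}

\section{Proof of main results}\label{sec:main}

\subsection{Proof of Theorem \ref{th:unweighted}}

Fix $k$ and take the network $G_0$ of Proposition \ref{prop:networks}. Below,
``bounded'' means bounded independently of $k$. By (a), the weights of $G_0$ are
bounded positive integers, and its edge lengths and degrees are bounded. By (b)
and (c), each unit square contains a bounded number of its vertices.

We claim that, even when directions are ignored, every path of $G_0$ from $z$ to
$z'$ has weight at least $|z'-z|-3B$. For a directed path this follows from (d)
and $|V_0|\le B$. A general path splits into maximal pieces that go alternately
forward and backward in time. Let $n$ be a unit vector with
$\langle n,z'-z\rangle=|z'-z|$. Reversing the path if necessary, we may assume
that the time coordinate of $n$ is nonnegative. A piece with displacement
$\Delta$ has weight at least $|\Delta|-3B$. If it goes backward, then
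$\langle n,\Delta\rangle\le0.95|\Delta|$, because slopes are at most $3$, and
$|\Delta|\ge\tau_0/(2m)=B^3/(2m)$. So its weight is at least
$\langle n,\Delta\rangle+3B$. Summing over the pieces proves the claim.

Take the disjoint union of $G_0$, of its mirror image in the line $x=t$, and of
the unit square grid, and forget the directions. Join each vertex of the two
networks to a nearest grid point by an edge of weight $2B+1$. By the claim, no
path between two grid points is lighter than their Euclidean distance.

Conversely, let $u,v$ be grid points with $|u-v|\le\tau_{k+1}$. By symmetry, we
may assume that the segment $uv$ has slope at most $1$ in absolute value. If its
duration is at most $20\tau_0$, use the grid. Otherwise, choose two ports of
$G_0$ at bounded distance from $u$ and $v$, exactly as in the proof of Lemma
\ref{lem:ports}, and apply (e). In both cases we get a path whose weight exceeds
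$|u-v|$ by a bounded amount.

Next, multiply all positions and all weights by an integer $\lambda\ge2$, and
subdivide each edge into edges of weight $1$, evenly spaced along its segment.
Tile the plane by half-open squares of side $\lambda$. Each tile contains a
vertex of the dilated grid and at most $A\lambda$ vertices in all, where $A$ is
independent of $k$ and $\lambda$. Fix $\lambda\ge A$. Place the vertices of each
tile at distinct points of $\ZZ^2$ in that tile, and attach every unused point of
the tile as a leaf to its grid vertex.

We obtain an unweighted graph $G^{(k)}$ on $\ZZ^2$. Its edges have bounded
Euclidean length, and every vertex is at bounded graph distance from a vertex of
the dilated grid. So there is a constant $K$, independent of $k$, such that
$d_{G^{(k)}}(u,v)\ge|u-v|-K$ for all $u,v$, and $d_{G^{(k)}}(u,v)\le|u-v|+K$
whenever $|u-v|\le R_k$, where $R_k\to\infty$.

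Since the edge lengths are bounded, a diagonal argument gives a subsequence of
the graphs $G^{(k)}$ that stabilizes on every bounded region. Let $G$ be its
limit; it has bounded degree. Every path of $G$ is a path of some $G^{(k)}$,
which gives the lower bound in (\ref{eq:main}). For fixed $u,v$, all paths from
$u$ with at most $|u-v|+K$ edges stay in one bounded region, which gives the
upper bound. \qed

\subsection{Proof of Theorem \ref{th:lower}}

We may assume $K\le\log R$. Lemma \ref{lem:flat} provides a flat square of side
$\rho R$, where $\rho$ depends only on $h$. By Lemma \ref{lem:discrepancy},
$K\ge c_1\log(\rho R)\ge\frac12c_1\log R$ when $R$ is large enough in terms of
$h$. \qed

\subsection{Proof of Theorem \ref{th:grid}}

Take the graph $T$ of Lemma \ref{lem:rotation}, and multiply its positions and
weights by $4$. We realize it inside the square grid. A cell side of weight
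$4\alpha$ consists of four grid edges, which receive the weights $\frac12$,
$2\alpha-\frac12$, $2\alpha-\frac12$, $\frac12$. In the cell $[0,4]^2$, the {\it
spokes} are the path $(1,0),(1,1),(2,1),(2,2)$ and its three images under quarter
turns about the centre $(2,2)$. They meet only at the centre and cover all
interior grid points of the cell. We translate them to every cell and give each
of their edges the weight $(2\sqrt2-\frac12)/3$.

Cutting this subgraph at the corners and the centres splits it into trees. Each
tree consists of one side and two spokes, which lead to the two adjacent centres.
In such a tree, the two corners are at distance $4\alpha$. Each corner is at
distance $2\sqrt2$ from one centre and at distance $2\sqrt2+4\alpha-1$ from the
other. The two centres are at distance $4\sqrt2+4\alpha-2\ge4\sqrt2$. None of
these distances is smaller than the corresponding one in the dilated $T$, and
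every edge of the dilated $T$ is realized. So the distances between corners are
unchanged.

Any two grid points of a cell are now at distance at most $8\sqrt2<12$. Hence
giving weight $12$ to the remaining grid edges changes no distance. All weights
lie in $[\frac12,12]$, and every grid point is at bounded distance from a corner.
So (\ref{eq:main}) follows from Lemma \ref{lem:rotation}. \qed

\subsection{Proof of Corollary \ref{cor:coarse}}

Let $G$ be the graph of Theorem \ref{th:unweighted}. The identity of $\ZZ^2$ is a
quasi-isometry from $G$ to the square grid. Suppose that $\varphi$ is an additive
quasi-isometry from $G$ to a graph $H$. For each vertex $v$ of $H$, choose
$f(v)\in\ZZ^2$ such that $\varphi(f(v))$ is nearest to $v$. By (\ref{eq:main}),
there is one constant $K'$ such that $(H,f)$ is a $(K',R)$-model for every $R$.
By Theorem \ref{th:lower}, $H$ has a $K_h$ minor for every $h$. \qed

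\end{document}
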